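# Global well-posedness of the Benjamin–Ono and intermediate long wave equations for non-decaying data over a rough bottom

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper deals with the equation $\partial_tu=\partial_x(\mathrm{DN}u-u^2)$ on the line. Here $\mathrm{DN}$ is the Dirichlet to Neumann operator of a half-plane (Benjamin–Ono), of a flat strip (intermediate long wave), or of a channel with an arbitrary rough bottom. We prove that every real datum in the Kato space $H^3_{uloc}$ generates a unique global solution, with no assumption of decay, periodicity or smallness. For the Benjamin–Ono equation the amplitude grows at most linearly in time. As Dalibard and Prange do for boundary layers of infinite energy, we separate a flat part from a rough remainder, and we close Saint-Venant estimates on very large windows. The main new ingredient is a localization of the higher order energies which is transported by the flow.

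## 1. Introduction

Our purpose is to solve, for all times, the Cauchy problem

$$\partial_tu=\partial_x\left(\mathrm{DN}u-u^2\right),\qquad u|_{t=0}=u_0,\tag{1.1}$$

for a real function $u(t,x)$, $x\in\mathbb R$, when $u_0$ does not decay at infinity. Let $\zeta$ be the depth below the line $\Sigma=\{\zeta=0\}$. The domain $\Omega$ is either the half-plane $\{\zeta>0\}$, or any open set such that

$$\mathbb R\times(0,1)\subset\Omega\subset\mathbb R\times(0,H)\quad\text{for some }H\ge 1.\tag{1.2}$$

We set $\mathrm{DN}v=-\partial_\zeta\Phi|_\Sigma$, where $\Phi$ is harmonic in $\Omega$, equal to $v$ on $\Sigma$, and zero on the rest of the boundary.

For the half-plane, $\mathrm{DN}=|D|$ and (1.1) is the Benjamin–Ono equation [4, 22]. For a strip of depth $h$, $\mathrm{DN}=D\coth(hD)$ and (1.1) is, up to a constant drift, the intermediate long wave equation [16]. Both describe long internal waves. For a general $\Omega$ we obtain a variable depth version, which is not translation invariant and for which we know no Lax pair.

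The classical global theory relies on conserved integrals, which are infinite for data such as $\cos x+\cos(\sqrt2x)$. Let us recall some of what is known.

- For decaying or periodic data, see Abdelouhab, Bona, Felland and Saut [1]. The sharp results for Benjamin–Ono are due to Gérard, Kappeler and Topalov [13] and to Killip, Laurens and Vişan [17].
- Iório, Linares and Scialom [15], Fonseca and Linares [9] and Gallo [10] allow non-decaying data whose derivatives are square integrable.
- Aitzhan and Ambrose [2] and Papenburg [23] construct solutions with quasi-periodic data, locally in time.
- Alazard, Burq and Zuily [3] solve the water wave system in Kato spaces, also locally in time.
- For the cubic Schrödinger equation, global existence with bounded data was asked by Dodson, Soffer and Spencer [7]. It has recently been addressed by Klaus [18] and by Kotani, Wang, Xu and Zhang [19].

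To our knowledge, global existence for general smooth bounded data was open for (1.1), even for the Benjamin–Ono equation. Our main result is the following.

**Theorem 1.** *Let $\Omega$ be as above, let $k\ge2$ be an integer, and let $u_0\in H^{k+1}_{uloc}(\mathbb R)$ be real. Then (1.1) has a solution $u\in L^\infty_{loc}(\mathbb R;H^k_{uloc})$, and*

$$\|u(t)\|_{H^k_{uloc}}\le\exp\left(e^{C(1+|t|)}\right),\tag{1.3}$$

*where $C$ depends only on $k$, $H$ and a bound for $\|u_0\|_{H^{k+1}_{uloc}}$. This solution is unique in $L^\infty_{loc}(\mathbb R;W^{1,\infty})$. For $u_0,\tilde u_0$ in a bounded subset of $H^3_{uloc}$,*

$$\sup_{|t|\le T}\|u(t)-\tilde u(t)\|_\infty\le C_T\|u_0-\tilde u_0\|_\infty^{1/3}.\tag{1.4}$$

**Theorem 2.** *For the Benjamin–Ono equation with $u_0\in H^3_{uloc}$, there is a constant $C$, depending only on a bound for $\|u_0\|_{H^3_{uloc}}$, such that for all $t$*

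$$\|u(t)\|_\infty\le C(1+|t|),\qquad \sup_{x_0\in\mathbb R}\frac1{1+|t|}\int_{|x-x_0|\le1+|t|}u(t,x)^2dx\le C.$$

**Remark 1.1.**

- If $u_0$ is bounded together with all its derivatives, Theorem 1 applies for every $k$. The solution is then smooth for all times.
- Suppose that $\Omega$ is a half-plane or a flat strip and that $u_0\in H^3_{uloc}$ is almost periodic. By (1.4) and translation invariance, every $\varepsilon$-almost period of $u_0$ is a $C_T\varepsilon^{1/3}$-almost period of $u(t)$. Hence $u(t)$ is almost periodic, and its frequency module is contained in that of $u_0$ [8, Chapter 4]. This covers all real trigonometric polynomials, whatever their size and frequencies.
- We do not claim that the loss of one derivative, or the growth rates, are optimal.

The setting of Kato spaces over a rough bottom, and some auxiliary steps of the proof, follow the work of Dalibard and Prange [6] on the Stokes–Coriolis system, which builds on Gérard-Varet and Masmoudi [14] and on Ladyzhenskaya and Solonnikov [20]. In that work one isolates a flat region, where the Dirichlet to Neumann operator is explicit and can be extended to Kato spaces. One then estimates truncated solutions on windows of an auxiliary length. This length is taken so large that the exchanges with the exterior are absorbed by the supremum of the energy over all windows. Two obstacles appear when this is tried on (1.1).

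1. There is no dissipation. The flux of the local $H^k$ energy involves more than $k$ derivatives, so the local estimates do not close at any order.
2. The problem is critical. A window of length $R$ carries a mass $\int u^2$ of order $R$. A soliton with this mass has speed of order $R$, so it crosses the window in a time of order one, however large $R$ is.

To remove the first obstacle, we replace the cut-off by the resolvent of an operator which is transported by the Benjamin–Ono flow. This operator and its commutation relations are not ours. They underlie Gérard's explicit formula [11]; see also [12, 17, 24], and [5, 21] for the Lax pair. The idea of treating finite depth as a smoothing perturbation of the Benjamin–Ono conservation laws appears, in $H^s$, in [25]. Our contribution is to extract from this resolvent uniformly local energies of every order, which are stable under such perturbations.

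As for the second obstacle, these energies give a lifespan which depends only on the mean density of $u^2$ at large scales. We control this density by enlarging the window at each time step. Windows adapted to the size of the solution were used for other equations in [7, 26].

Section 2 contains the tools and the construction of the solution. The a priori estimates are derived in Section 3, and uniqueness is proved in Section 4. The algebraic identities are checked in the Appendix.

### Notations

We write $\hat g(\xi)=\int e^{-ix\xi}g\,dx$ and $D=-i\partial_x$, and $\|\cdot\|$ is the norm of $L^2(\mathbb R)$. The projector onto positive frequencies is $\Pi$. We set $g_+=\Pi g$, $g_-=g-g_+$ and $T_bg=\Pi(bg)$. We also set $H^m_+=\Pi H^m$, $H^\infty=\bigcap_m H^m$ and $H^\infty_+=\Pi H^\infty$.

Throughout, $z=x_0+iy$ with $y>0$. Our windows are the Poisson kernels:

$$\rho_z(x)=\frac{y}{\pi|x-z|^2},\qquad \|g\|_z^2=\int|g|^2\rho_z,\qquad |g|_y=\sup_{x_0\in\mathbb R}\|g\|_{x_0+iy}.$$

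Up to absolute constants, $|g|_y^2$ is the largest mean value of $|g|^2$ on an interval of length $2y$. For $y\le y'$, the ratio $\rho_{x_0+iy}/\rho_{x_0+iy'}$ lies between $y/y'$ and $y'/y$. Using also the semigroup property of the Poisson kernel, we have

$$|\rho_z'|\le y^{-1}\rho_z,\qquad |g|_{y'}\le|g|_y\le(y'/y)^{1/2}|g|_{y'}.\tag{1.5}$$

For $\kappa\ge1$ we define

$$|g|_{m,\kappa,y}=\sum_{j=0}^m\kappa^{-j}|\partial_x^jg|_y,\qquad \|g\|_{m,\kappa}=\|(1+D/\kappa)^mg\|\quad(g\in H^m_+).$$

The second norm is equivalent to $\sum_{j\le m}\kappa^{-j}\|\partial_x^jg\|$, uniformly in $\kappa$. The same symbol denotes the associated operator norm on $H^m_+$. The Kato space $H^m_{uloc}$ is normed by $|g|_{m,1,1}$.

Unless stated otherwise, constants depend only on $H$ and on the number of derivatives involved.

## 2. Reduction to a forced Benjamin–Ono equation and main tools

### 2.1 The Dirichlet to Neumann operator of the half-plane

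For $g\in L^2$, the function $g_+$ extends holomorphically by $g_+(z)=\frac1{2\pi i}\int\frac{g(x)}{x-z}dx$. We localize $g$ near $z$ by setting

$$J_zg:=\Pi\Big(\frac g{x-z}\Big)=\frac{g_+-g_+(z)}{x-z}.\tag{2.1}$$

The two expressions agree because $g_-/(x-z)$ and $1/(x-z)$ have only negative frequencies. Consequently

$$\|g_+-g_+(z)\|_z=(y/\pi)^{1/2}\|J_zg\|\le\|g\|_z.\tag{2.2}$$

**Lemma 2.1.** *For all real $v\in H^1(\mathbb R)$ and all $z$,*

$$\big\||D|v\big\|_z\le C\left(\|v'\|_z+y^{-1}\|v\|_z\right),$$

$$\Big|\int(\rho_zv)'\,|D|v\Big|\le Cy^{-1}\|v\|_z\left(\|v'\|_z+y^{-1}\|v\|_z\right).$$

*Proof.* Let $g=v'$, so that $g=2\operatorname{Re}g_+$ and $|D|v=2\operatorname{Im}g_+$. An integration by parts gives

$$|g_+(z)|=\frac1{2\pi}\Big|\int\frac{v\,dx}{(x-z)^2}\Big|\le\frac{\|v\|_z}{2y}.$$

Together with (2.2), this proves the first bound. By the Poisson formula,

$$\int\rho_zv'\,|D|v=2\operatorname{Im}\int\rho_zg_+^2=2\operatorname{Im}\left(g_+(z)^2\right).$$

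The remaining term $\int\rho_z'v\,|D|v$ is estimated by (1.5) and the first bound. ∎

### 2.2 The Dirichlet to Neumann operator over a rough bottom

**Lemma 2.2.** *On $H^1(\mathbb R)$ we have $\mathrm{DN}=|D|+Q$, where*

$$\|\partial_x^jQv\|_z\le C_j\|v\|_z\qquad\text{for all }j\ge0\text{ and }y\ge1.\tag{2.3}$$

*Proof.* For the half-plane, $Q=0$. Assume (1.2). Let $\theta(\zeta)$ be smooth, equal to $1$ for $\zeta\le1/2$ and to $0$ for $\zeta\ge3/4$. Let $\Phi_0=e^{-\zeta|D|}v$. Then $\Phi=\theta\Phi_0+\Psi$, where $\Psi\in H^1_0(\Omega)$ solves

$$-\Delta\Psi=g:=\theta''\Phi_0+2\theta'\partial_\zeta\Phi_0.$$

Thus $Qv=-\partial_\zeta\Psi|_\Sigma$.

The source $g$ is supported in $\{1/2\le\zeta\le3/4\}$, and $|g|\le C\rho_i*|v|$. Since $\rho_i*\rho_z=\rho_{z+i}\le2\rho_z$, Jensen's inequality yields $\int_\Omega\rho_z|g|^2\le C\|v\|_z^2$.

Set $E=\int_\Omega\rho_z|\nabla\Psi|^2$. The Poincaré inequality in $\zeta$ gives $\int_\Omega\rho_z|\Psi|^2\le H^2E$. Testing the equation with $\rho_z\Psi$, we obtain

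$$E\le\frac HyE+CH\|v\|_zE^{1/2}.$$

For $y\ge2H$ the first term on the right is absorbed, so that $E\le C\|v\|_z^2$. The same bound follows for $1\le y\le2H$, because the weights are comparable.

Finally, $\Psi$ is harmonic for $0<\zeta<1/2$ and vanishes on $\Sigma$. By odd reflection and interior estimates,

$$|\partial_x^jQv(x)|^2\le C_j\int_{x-1/4}^{x+1/4}\int_0^{1/4}|\Psi|^2.$$

We integrate against $\rho_z$ to conclude. ∎

Multiplying (2.3) by $y^{1/2}$ and letting $y\to\infty$ shows that $Q$ maps $L^2$ continuously into every $H^j$.

The space $C_0^\infty$ is dense in the weighted Sobolev space $H^1(\rho_i\,dx)$, which contains $H^1_{uloc}$. Hence $\mathrm{DN}$ extends continuously from $H^1(\rho_i\,dx)$ to $L^2(\rho_i\,dx)$. Lemmas 2.1 and 2.2 remain true for this extension.

**Definition 2.3.** A solution of (1.1) on a compact interval $I\ni0$ is a real function $u\in L^\infty(I;W^{1,\infty})$ such that, for all $\varphi\in C_0^\infty(\mathbb R)$ and $t\in I$,

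$$\int u(t)\varphi=\int u_0\varphi-\int_0^t\!\!\int(\mathrm{DN}u-u^2)\varphi'.$$

From now on we write (1.1) as

$$\partial_tu=\mathcal B(u)+f,\qquad \mathcal B(u):=\partial_x(|D|u-u^2),\qquad f:=\partial_xQu.\tag{2.4}$$

The change $(t,x)\mapsto(-t,-x)$ only replaces $\Omega$ by its mirror image, so we consider $t\ge0$.

### 2.3 A localization transported by the flow

We first compare the norms of $J_zg$ with the uniformly local norms of $g$.

**Lemma 2.4.** *Let $k\ge1$. There is $C_*=C_*(k)\ge1$ such that, for all real $g\in H^\infty$, all $\kappa,y\ge1$ and $0\le m\le k$,*

$$y^{1/2}\|J_zg\|_{k,\kappa}\le C_*|g|_{k,\kappa,y},\tag{2.5}$$

$$|g|_{k,\kappa,y}\le|g|_y+C_*\sup_{x_0}y^{1/2}\|J_{x_0+iy}g\|_{k,\kappa},\tag{2.6}$$

$$\|g\|_\infty+\|T_g\|_{m,\kappa}\le C_*(\kappa y)^{1/2}|g|_{k,\kappa,y}.\tag{2.7}$$

*Proof.* The bound (2.5) follows from the first expression in (2.1) and the Leibniz rule.

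Let $w=J_zg$. The second expression in (2.1) gives, for $j\ge1$,

$$\partial_x^jg_+=(x-z)\partial_x^jw+j\partial_x^{j-1}w.$$

We take the $L^2$ norm on $\{|x-x_0|<y\}$, use $g=2\operatorname{Re}g_+$, and take the supremum over $x_0$. This proves (2.6).

The space $H^k_{uloc}$ embeds in $W^{k-1,\infty}$ and acts by multiplication on $H^m$ for $0\le m\le k$. Indeed, the only term of the Leibniz formula that contains $\partial_x^kg$ is handled by $\|h\,\partial_x^kg\|\le C|\partial_x^kg|_1\|h\|_{H^1}$. After rescaling, the left side of (2.7) is therefore at most $C|g|_{k,\kappa,1/\kappa}$. We conclude with (1.5). ∎

Define the operator $G$ by $\widehat{Gg}=i\hat g'$ on $(0,\infty)$, with domain

$$\mathcal D=\{g\in H^\infty_+:\ \hat g\in H^1(0,\infty),\ Gg\in H^\infty_+\}.$$

For $\tau\in\mathbb R$, the equation $(G-2\tau D-z)w=g_+$ is a first order differential equation in $\xi$. Its nonzero homogeneous solutions grow like $e^{y\xi}$. Hence $G-2\tau D-z$ is a bijection from $\mathcal D$ onto $H^\infty_+$, and $w=J_{z,\tau}g$ is given by

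$$\widehat{J_{z,\tau}g}(\xi)=i\int_0^\infty e^{iz\eta}e^{i\tau((\xi+\eta)^2-\xi^2)}\hat g(\xi+\eta)\,d\eta,\qquad\xi>0.$$

In particular $J_{z,0}=J_z$. Since $(1+\xi/\kappa)^m$ increases with $\xi$, Minkowski's inequality gives

$$\|J_{z,\tau}\|_{m,\kappa}\le y^{-1}.\tag{2.8}$$

The resolvent identity $J_{z,\tau}=J_z+2\tau J_{z,\tau}DJ_z$ then implies, for $|\tau|\le y/(2\kappa)$,

$$\|J_{z,\tau}g\|_{m,\kappa}\le\|J_zg\|_{m,\kappa}+\kappa^{-1}\|DJ_zg\|_{m,\kappa}\le2\|J_zg\|_{m+1,\kappa}.\tag{2.9}$$

For real $u\in H^\infty$, we set

$$L=D-T_u,\qquad P=i\left(D^2-2T_uD-2T_{Du_-}\right).$$

The following identities are known [11, 17]. We verify them in the Appendix.

**Lemma 2.5.** *The operators $L$ and $P$ preserve $H^\infty_+$ and $\mathcal D$, and $P$ is skew-symmetric on $H^\infty_+$. Moreover,*

$$Pu_+=\Pi\mathcal B(u),\qquad[P,L]=-T_{\mathcal B(u)},\qquad[P,G]=2L\ \text{ on }\mathcal D.$$

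Along a solution of (2.4) in $H^\infty$ we therefore have

$$\partial_tu_+=Pu_++f_+,\qquad\partial_tL=[P,L]-T_f.\tag{2.10}$$

**Lemma 2.6.** *Let $u\in C^1([t_0,t_1];H^\infty)$ solve (2.4), and let $t_*\in\mathbb R$. Set*

$$\tau(s)=t_*-s,\qquad A(s)=G-2\tau(s)L(s).$$

*Assume that $2|\tau(s)|\,\|u(s)\|_\infty<y$ on $[t_0,t_1]$. Then $A-z$ is a bijection from $\mathcal D$ onto $H^\infty_+$, with*

$$(A-z)^{-1}=(1+2\tau J_{z,\tau}T_u)^{-1}J_{z,\tau}.\tag{2.11}$$

*The function $w=(A-z)^{-1}u_+$ belongs to $C^1([t_0,t_1];H^\infty_+)$ and satisfies*

$$(\partial_s-P)w=(A-z)^{-1}\left(f_+-2\tau T_fw\right).\tag{2.12}$$

*Proof.* By the Leibniz rule,

$$\|T_u\|_{m,\kappa'}\le\sum_{l=0}^m\binom ml\kappa'^{-l}\|\partial_x^lu\|_\infty.$$

The right side tends to $\|u\|_\infty$ as $\kappa'\to\infty$, uniformly in $s$. In view of (2.8), the Neumann series for (2.11) converges in every $H^m_+$, uniformly in $s$. The solution $h$ obtained in this way from $g\in H^\infty_+$ satisfies $h=J_{z,\tau}(g-2\tau T_uh)$, so it lies in $\mathcal D$. This proves the first assertion.

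The differences $A(s')-A(s)$ do not involve $G$, and $\tau L$ is of class $C^1$ in $s$ as an operator from $H^{m+1}_+$ to $H^m_+$. The resolvent identity then shows that $w$ is $C^1$ in every $H^m_+$, with $\partial_sw\in\mathcal D$ and

$$(A-z)\partial_sw=\partial_su_+-(\partial_sA)w.$$

By Lemma 2.5 and (2.10),

$$\partial_sA=2L-2\tau\left([P,L]-T_f\right)=[P,A]+2\tau T_f.$$

On the other hand, $Pw\in\mathcal D$ and $(A-z)Pw=Pu_+-[P,A]w$. Subtracting the two identities gives (2.12). ∎

At $s=t_*$ we have $w=J_zu(t_*)$. Thus Lemma 2.6 carries the localized solution back in time by a skew-symmetric evolution, and no flux term appears.

### 2.4 Strategy of the proof

We truncate the datum. Choose real $u_{0,n}\in C_0^\infty$ such that $u_{0,n}\to u_0$ in $L^2_{loc}$ and $\|u_{0,n}\|_{H^{k+1}_{uloc}}\le C\|u_0\|_{H^{k+1}_{uloc}}$.

For data in $H^\infty$, the classical energy method (see [1]) gives a maximal solution $u_n\in C^1([0,T_n);H^\infty)$, which can be continued as long as $\|\partial_xu_n\|_\infty$ stays bounded. The term $\partial_xQ$ does not affect this method, because it is bounded on every $H^m$. Indeed $\partial_x|D|$ is skew-symmetric, so the usual estimate

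$$\frac d{dt}\|u\|_{H^m}^2\le C_m(1+\|\partial_xu\|_\infty)\|u\|_{H^m}^2$$

still holds. The heart of the paper is a bound that does not depend on the truncation.

**Proposition 2.7.** *Let $k\ge2$, and let $u\in C^1([0,T];H^\infty)$ solve (1.1). Then*

$$\sup_{0\le t\le T}\|u(t)\|_{H^k_{uloc}}\le\exp\left(e^{C(1+T)}\right),$$

*where $C$ depends only on $k$, $H$ and a bound for $\|u(0)\|_{H^{k+1}_{uloc}}$.*

Let us deduce the existence part of Theorem 1. Since $H^2_{uloc}\subset W^{1,\infty}$, each $u_n$ is global. The sequence $(u_n)$ is bounded in $L^\infty(0,T;H^k_{uloc})$ for every $T$.

Estimate (4.1) below, whose proof does not use Proposition 2.7, gives for every $y\ge1$

$$\limsup_{n,n'\to\infty}\ \sup_{0\le t\le T}\int|u_n(t)-u_{n'}(t)|^2\rho_i\le C_Ty^{-1}.$$

Hence $(u_n)$ converges in $C([0,T];L^2(\rho_i\,dx))$. By interpolation with the bound in $H^2_{uloc}$, it converges in $C([0,T];H^1(\rho_i\,dx))$. We may therefore pass to the limit in Definition 2.3, and the limit satisfies (1.3).

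## 3. Estimates for the truncated problem

In this section $u$ is a solution with values in $H^\infty$, and $k\ge2$ is fixed. For $R,\kappa\ge1$, define

$$\mathcal N_{R,\kappa}(g)=|g|_R+\sup\Big\{y^{1/2}\|J_{z,\tau}g\|_{k,\kappa}:\ y=\operatorname{Im}z\ge R,\ |\tau|\le\frac y{2\kappa}\Big\}.$$

The proof of Proposition 2.7 rests on two estimates. The first is a Saint-Venant estimate for the mass.

**Lemma 3.1.** *There is a constant $C_0$ such that, for $y\ge1$ and $t\ge t_0$,*

$$|u(t)|_y^2\le e^{C_0(t-t_0)}\Big(|u(t_0)|_y^2+\frac{C_0}y\int_{t_0}^t\left(|u|_y|\partial_xu|_y+\|u\|_\infty|u|_y^2\right)ds\Big).\tag{3.1}$$

The second controls the derivatives on a time interval whose length does not depend on $R$.

**Proposition 3.2.** *There is a constant $C_1\ge1$ with the following property. Given $M\ge1$, set*

$$a=(4C_*C_1M)^2,\qquad\delta=\frac1{4aC_1^2}.$$

*Let $R\ge1$ and $\kappa=aR$, and assume that $\mathcal N_{R,\kappa}(u(t_0))\le M$. Then, for all $t\in[t_0,t_0+\delta]$ in the interval of existence,*

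$$|u(t)|_{k,\kappa,R}\le C_1M,\qquad\|u(t)\|_\infty\le\kappa/2,\tag{3.2}$$

$$y^{1/2}\|J_{z,\tau}u(t)\|_{k,\kappa}\le C_1M\qquad\text{for }y\ge R,\ |\tau|\le\frac y{4\kappa}.\tag{3.3}$$

We begin with the induction, and prove these two statements afterwards.

### 3.1 Induction

Let $K=\|u(0)\|_{H^{k+1}_{uloc}}$. Let $M\ge1$ and $\lambda\ge2$ be parameters to be chosen, and let $a,\delta$ be given by Proposition 3.2. Set

$$R_n=\lambda^n,\qquad\kappa_n=aR_n,\qquad t_n=n\delta.$$

We claim that, for suitable $M$ and $\lambda$,

$$\mathcal N_{R_n,\kappa_n}(u(t_n))\le M\qquad\text{whenever }t_n\le T.\tag{3.4}$$

The constants $C$ below do not depend on $M$, $\lambda$, $n$ or $T$.

For $n=0$, the bounds (2.9) and (2.5) give $\mathcal N_{1,a}(u(0))\le CK$.

Assume that (3.4) holds at the ranks $0,\dots,n$, and that $t_{n+1}\le T$. We first estimate the mass on the new window. On $[t_j,t_{j+1}]$, with $j\le n$, we use (3.2) and (1.5). They show that the integrand in (3.1), for $y=R_{n+1}$, is at most $C\kappa_jM^2$. We apply (3.1) from time $0$. Since $a\delta\le1$ and $\sum_{j\le n}R_j\le2R_{n+1}/\lambda$, we get

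$$|u(t_{n+1})|_{R_{n+1}}^2\le Ce^{C_0T}\left(K^2+M^2/\lambda\right).\tag{3.5}$$

Now let $g=u(t_{n+1})$, $y\ge R_{n+1}$ and $|\tau|\le y/(2\kappa_{n+1})$. Then $|\tau|\le y/(4\kappa_n)$, so (3.3) applies with $\kappa=\kappa_n$. We have

$$\|J_{z,\tau}g\|_{k,\kappa_{n+1}}\le C\left(\|J_{z,\tau}g\|+\lambda^{-k}\|J_{z,\tau}g\|_{k,\kappa_n}\right).$$

By (2.9) with $m=0$ and by (2.2),

$$\|J_{z,\tau}g\|\le\|J_zg\|+\kappa_{n+1}^{-1}\|DJ_zg\|\le Cy^{-1/2}|g|_y+\lambda^{-1}\|J_zg\|_{k,\kappa_n}.$$

Combining these bounds with (3.3) and (3.5), we obtain

$$\mathcal N_{R_{n+1},\kappa_{n+1}}(g)\le C\left(|g|_{R_{n+1}}+M/\lambda\right)\le C_2e^{C_0T/2}\left(K+M\lambda^{-1/2}\right).$$

We may assume that $C_2\ge1$, and that $C_2$ exceeds the constant found for $n=0$. The choice

$$M=1+2C_2e^{C_0T/2}K,\qquad\lambda=4C_2^2e^{C_0T}$$

then proves (3.4).

For $t\in[t_n,t_{n+1}]\cap[0,T]$, the bounds (3.2) and (1.5) give

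$$\|u(t)\|_{H^k_{uloc}}\le R_n^{1/2}\kappa_n^kC_1M.$$

Since $n\le T/\delta\le CTM^2$, Proposition 2.7 follows. ∎

### 3.2 Saint-Venant estimate

We prove Lemma 3.1. Multiplying (2.4) by $2\rho_zu$ gives

$$\frac d{dt}\|u\|_z^2=-2\int(\rho_zu)'\,|D|u+2\int\rho_zu\,\partial_xQu+\frac43\int\rho_z'u^3.$$

By Lemmas 2.1 and 2.2 and by (1.5), the right side is at most

$$C_0\|u\|_z^2+C_0y^{-1}\left(|u|_y|\partial_xu|_y+\|u\|_\infty|u|_y^2\right).$$

We apply Gronwall's lemma, and then take the supremum over $x_0$. ∎

### 3.3 Proof of the key proposition

We prove Proposition 3.2. In this paragraph, the constants $C$ do not depend on $C_1$, $M$ or $R$.

If $C_1\ge1+C_*$, then (2.6) gives $|u(t_0)|_{k,\kappa,R}\le C_1M$. By continuity in time, it is enough to prove (3.2) and (3.3) at a time $t\le t_0+\delta$ under the assumption

$$|u(s)|_{k,\kappa,R}\le2C_1M\qquad\text{for }t_0\le s\le t.\tag{3.6}$$

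*Step 1: the coefficients and the mass.* Lemma 2.2 gives $|f|_{k+1,\kappa,y}\le C|u|_y$ for all $y\ge1$. We have $(\kappa R)^{1/2}=\kappa a^{-1/2}$. By (2.7), (3.6) and the choice of $a$, it follows that for $0\le m\le k$

$$\|u\|_\infty+\|T_u\|_{m,\kappa}\le\kappa/2,\qquad\|T_f\|_{m,\kappa}\le C\kappa.\tag{3.7}$$

The integrand in (3.1), for $y=R$, is at most $8\kappa C_1^2M^2$. Since $\delta\kappa C_1^2/R=1/4$ and $\delta\le1$, we get

$$|u(s)|_R\le CM\qquad\text{on }[t_0,t].\tag{3.8}$$

*Step 2: the transported localization.* Fix $z$ with $y\ge R$, and fix $\tau_1$ with $|\tau_1|\le y/(4\kappa)$. Take $t_*=t+\tau_1$. Since $\delta\le R/(4\kappa)$, the function $\tau(s)=t_*-s$ satisfies $|\tau|\le y/(2\kappa)$ on $[t_0,t]$.

By (2.8) and (3.7), Lemma 2.6 applies and $\|2\tau J_{z,\tau}T_u\|_{k,\kappa}\le1/2$. Formula (2.11) then yields, for all $g\in H^\infty_+$,

$$\tfrac23\|J_{z,\tau}g\|_{k,\kappa}\le\|(A-z)^{-1}g\|_{k,\kappa}\le2\|J_{z,\tau}g\|_{k,\kappa}.\tag{3.9}$$

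Let $w=(A-z)^{-1}u_+$, and let $r$ be the right side of (2.12). We use (3.9), (2.8) and (2.9), and then (2.5), (3.7) and (3.8). This gives

$$\|r\|_{k,\kappa}\le4\|J_zf\|_{k+1,\kappa}+\frac{4|\tau|}y\|T_f\|_{k,\kappa}\|w\|_{k,\kappa}\le C\left(y^{-1/2}M+\|w\|_{k,\kappa}\right).\tag{3.10}$$

*Step 3: the energy of order $k$.* Let $\Lambda=1+L/\kappa$. By (3.7), for $0\le m<k$,

$$\tfrac12\|g\|_{m+1,\kappa}\le\|\Lambda g\|_{m,\kappa}\le\tfrac32\|g\|_{m+1,\kappa}.$$

Hence $V=\Lambda^kw$ satisfies $C^{-1}\|w\|_{k,\kappa}\le\|V\|\le C\|w\|_{k,\kappa}$. From (2.10) and (2.12),

$$(\partial_s-P)V=\Lambda^kr-\frac1\kappa\sum_{l=0}^{k-1}\Lambda^lT_f\Lambda^{k-1-l}w.$$

By (3.7) and (3.10), the right side has $L^2$ norm at most $C(\|V\|+y^{-1/2}M)$. Since $P$ is skew-symmetric and $\delta\le1$, Gronwall's lemma gives

$$\|V(t)\|\le C\left(\|V(t_0)\|+y^{-1/2}M\right).$$

By (3.9) and the assumption on $u(t_0)$, we have $\|V(t_0)\|\le Cy^{-1/2}M$. Using (3.9) again at time $t$, we obtain

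$$y^{1/2}\|J_{z,\tau_1}u(t)\|_{k,\kappa}\le CM.\tag{3.11}$$

*Step 4: conclusion.* Take $\tau_1=0$ and $y=R$ in (3.11). With (2.6) and (3.8), this gives $|u(t)|_{k,\kappa,R}\le CM$. We now choose $C_1$ larger than $1+C_*$, than this last constant, and than the constant in (3.11). Together with (3.7), this proves (3.2) and (3.3). ∎

### 3.4 The case of infinite depth

We prove Theorem 2. By the construction of paragraph 2.4, it is enough to consider solutions with values in $H^\infty$. Here $f=0$, and constants may depend on a bound for $\|u_0\|_{H^3_{uloc}}$. By (2.7), there is such a constant $\mu\ge1$ with $\|T_{u_0}\|_{1,1}\le\mu$.

*The localized energy.* Fix $t>0$, and apply Lemma 2.6 on $[0,t]$ with $t_*=t$ and $y$ large. Both $w$ and $Lw$ are annihilated by $\partial_s-P$. Therefore

$$\|J_zu(t)\|^2+\|L(t)J_zu(t)\|^2=\|w_0\|^2+\|L(0)w_0\|^2,\tag{3.12}$$

where

$$w_0=(1+2tJ_{z,t}T_{u_0})^{-1}J_{z,t}u_0.$$

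On the half-plane $\{y>4\mu t\}$, both $w_0$ and $J_zu(t)$ are holomorphic functions of $z$ with values in $H^1_+$. The two sides of (3.12) are thus real analytic there, so (3.12) holds on this whole half-plane.

For $y\ge1+4\mu t$, the bounds (2.8), (2.9) and (2.5) give $\|w_0\|_{1,1}\le4\|J_zu_0\|_{2,1}\le Cy^{-1/2}$. Hence

$$\|J_zu(t)\|+\|L(t)J_zu(t)\|\le Cy^{-1/2}\qquad\text{for }y\ge1+4\mu t.\tag{3.13}$$

*The local means.* Fix $T>0$ and $y\ge1+4\mu T$. Let $m(t)=\int u(t)\rho_z=2\operatorname{Re}u_+(t,z)$. By (2.2) and (3.13), we have $\|u(t)\|_z\le|m(t)|+C$ on $[0,T]$. Moreover $\big||D|\rho_z'\big|=|\partial_y\rho_z'|\le Cy^{-2}\rho_z$. The equation therefore gives

$$|m'(t)|=\Big|\int\rho_z'\left(|D|u-u^2\right)\Big|\le Cy^{-1}\left(1+m(t)^2\right).$$

Take $y=C_3(1+T)$ with $C_3$ large. Then $|m|\le\|u_0\|_\infty+1$ on $[0,T]$, and so $|u(T)|_y\le C$. This is the second bound of Theorem 2.

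*The amplitude.* Let $w=J_zu(T)$, with the same $y$. By (1.5), $|u(T)|_1^2\le Cy$. Summing the one-dimensional Sobolev inequality over unit intervals gives

$$\|u(T)w\|^2\le Cy\,\|w\|\left(\|w\|+\|Dw\|\right).$$

Since $\|Dw\|\le\|L(T)w\|+\|u(T)w\|$, Young's inequality and (3.13) yield $\|Dw\|\le Cy^{1/2}$. Thus $y^{1/2}\|w\|_{1,y}\le C$, uniformly in $x_0$.

We now apply (2.6) and (2.7) with one derivative and $\kappa=y$. They give $\|u(T)\|_\infty\le Cy$, which completes the proof. ∎

## 4. Uniqueness

Let $u,\tilde u$ be two solutions on $[0,T]$, bounded in $W^{1,\infty}$ by some $K\ge1$. In this section, constants may depend on $K$ and $T$. The difference $v=u-\tilde u$ solves

$$\partial_tv=\partial_x\left(|D|v+Qv-bv\right),\qquad b=u+\tilde u.$$

We have $v\in L^2(0,T;H^1(\rho_zdx))$, and by Section 2 its time derivative belongs to the dual of this space. We may therefore test the equation with $\rho_zv$. For $y\ge1$ we get

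$$\frac d{dt}\|v\|_z^2=-2\int(\rho_zv)'\,|D|v+2\int\rho_zv\,\partial_xQv+\int\left(\rho_z'b-\rho_z\partial_xb\right)v^2.$$

We use Lemmas 2.1 and 2.2, together with $\|\partial_xv\|_z\le2K$. The right side is then at most

$$C\|v\|_z^2+Cy^{-1}\|v\|_z\le C\left(\|v\|_z^2+y^{-2}\right).$$

By Gronwall's lemma and the comparison of the weights, for all $y\ge1$ and $t\le T$,

$$\|v(t)\|_{x_0+i}^2\le y\|v(t)\|_{x_0+iy}^2\le C\left(y\|v(0)\|_{x_0+iy}^2+y^{-1}\right).\tag{4.1}$$

If $v(0)=0$, we let $y\to\infty$ and find $v=0$.

If $0<|v(0)|_1\le1$, we take $y=|v(0)|_1^{-1}$ and obtain $|v(t)|_1^2\le C|v(0)|_1$. The same inequality is trivial when $|v(0)|_1>1$. Since $v(t)$ is bounded in $W^{1,\infty}$, we also have $\|v(t)\|_\infty^3\le C|v(t)|_1^2$. This proves (1.4), and the proof of Theorem 1 is complete. ∎

## Appendix A. Proof of Lemma 2.5

Let $b,c\in H^\infty$. The operator $T_b$ preserves $H^\infty_+$, and we have $[D,T_b]=T_{Db}$ and $T_b^*=T_{\bar b}$. Moreover, $T_bT_c=T_{bc}$ whenever $b_+=0$ or $c_-=0$. We write $\alpha=Du_-$, so that $\bar\alpha=-Du_+$.

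**Skew-symmetry.** We have

$$(T_uD+T_\alpha)^*=T_uD+T_{Du}-T_{Du_+}=T_uD+T_\alpha.$$

Hence $P$ is skew-symmetric.

**The first identity.** We have $\mathcal B(u)=i(D^2u_+-D^2u_--2uDu)$ and $\Pi(u_-Du_-)=0$. Therefore

$$\Pi\mathcal B(u)=i\left(D^2u_+-2T_uDu_+-2T_\alpha u_+\right)=Pu_+.$$

**The second identity.** We compute

$$[P,D]=i\left(2T_{Du}D+2T_{D^2u_-}\right),$$

$$[P,T_u]=i\left(T_{D^2u}+2T_{Du}D-2T_uT_{Du}-2T_\alpha T_u+2T_uT_\alpha\right).$$

Since $T_uT_{Du}=T_{uDu_+}+T_uT_\alpha$ and $T_\alpha T_u=T_{u\alpha}$, the last three terms in the bracket add up to $-2T_{uDu}$. Subtracting, we find

$$[P,L]=i\,T_{2D^2u_--D^2u+2uDu}=-T_{\mathcal B(u)}.$$

**The third identity.** Let $g\in\mathcal D$. Then $Dg\in\mathcal D$, $[G,D]g=ig$ and $\widehat{Dg}(0^+)=0$.

The distributional derivative of $\hat g$ on $\mathbb R$ is $\hat g'\mathbf 1_{\xi>0}+\hat g(0^+)\delta_0$. Differentiating $\widehat{T_bg}=(2\pi)^{-1}\hat b*\hat g$ on $(0,\infty)$, we see that $T_bg\in\mathcal D$ and

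$$[G,T_b]g=\frac i{2\pi}\hat g(0^+)\,b_+.$$

In particular $L$ and $P$ preserve $\mathcal D$, and

$$[G,D^2]=2iD,\qquad[G,T_uD]=iT_u,\qquad[G,T_\alpha]=0.$$

It follows that $[G,P]=-2D+2T_u=-2L$. ∎
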